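\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Optimal Regularity in the Signorini Problem and the Fractional Obstacle Problem for Operators of H\"{o}rmander type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study thin obstacle problems for smooth vector fields satisfying H\"{o}rmander's condition of arbitrary step. We prove that solutions to the subelliptic Signorini problem are intrinsically $C^{1,1/2}$ up to the non-characteristic boundary, and that solutions to the obstacle problem for the power $s\in(0,1)$ of a sub-Laplacian are intrinsically $C^{1,s}$. These exponents are optimal. For linearly independent vector fields, and in particular on every Carnot group, we also obtain an expansion at each free boundary point and show that the regular part of the free boundary is an intrinsic $C^{1,\gamma}$ hypersurface of the thin space. No subelliptic frequency formula is used. The proof is a dyadic blow-up argument, of the kind used by Frentz for the subelliptic thick obstacle problem, combined with a Liouville theorem.
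\end{abstract}

\section{Introduction}

This paper concerns subelliptic obstacle problems in which the constraint acts only on a hypersurface. Let $O\subset\R^{n+1}$ be a bounded domain, with points $(x,y)\in\R^n\times\R$, and put $O^+=O\cap\{y>0\}$, $\Sigma=O\cap\{y=0\}$. Let $X=\{X_0,\dots,X_q\}$ be smooth vector fields on $O$ of the form
\begin{equation}\label{fields}
X_0=\partial_y,\qquad X_j=\sum_{k=1}^nc_{jk}(x,y)\partial_{x_k},\quad 1\le j\le q,
\end{equation}
and assume that
\begin{equation}\label{hor}
\operatorname{rank}\operatorname{Lie}[X_0,\dots,X_q]=n+1\quad\text{at every point of }O.
\end{equation}
The fields $X_1,\dots,X_q$ need not be bracket generating on $\Sigma$. Given $s\in(0,1)$, $a=1-2s$ and smooth functions $b=(b_0,\dots,b_q)$, we set
\[
\cL u=y^{-a}\partial_y(y^a\partial_yu)-\sum_{j=1}^qX_j^*X_ju-b\cdot Xu,\qquad \cN u=-\lim_{y\to0^+}y^a\partial_yu,
\]
where $X_j^*$ is the formal adjoint of $X_j$. For $f\in L^\infty(O^+)$ we consider weak solutions, see Definition \ref{def}, to
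\begin{equation}\label{obs}
\begin{cases}
-\cL u=f&\text{in }O^+,\\
\min\{u,\cN u\}=0&\text{on }\Sigma.
\end{cases}
\end{equation}
The free boundary $\Gamma=\Gamma(u)$ is the boundary of $\{u(\cdot,0)>0\}$ relative to $\Sigma$. For $s=1/2$, \eqref{obs} is the local form of the Signorini problem at a non-characteristic boundary point. When the $c_{jk}$ do not depend on $y$, it is the local form of the obstacle problem for a fractional sub-Laplacian.

Let $d$ be the Carnot-Carath\'eodory distance of $X$, let $d\mu=y^a\,dx\,dy$, and put
\[
M=\|u\|_{L^2(O^+,\mu)}+\|f\|_{L^\infty(O^+)}.
\]
The H\"older spaces $\cC_X^{1,\sigma}$ are defined in Section 2. Constants $c$ may depend on $X$, $b$, $s$ and on the sets and exponents in the statement, but not on $u$ or $f$. Our first result is the following.

\begin{theorem}\label{th1}
Assume \eqref{fields}-\eqref{hor}, let $u$ solve \eqref{obs} and let $K\subset O$ be compact.
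\begin{itemize}
\item[i)] The trace of $u$ satisfies $\|u\|_{\cC_X^{1,s}(K\cap\Sigma)}\le cM$.
\item[ii)] If $s=1/2$, then $\|u\|_{\cC_X^{1,1/2}(K\cap\{y\ge0\})}\le cM$.
\end{itemize}
\end{theorem}

To describe $u$ near $\Gamma$ we use the Euclidean profile
\begin{equation}\label{U}
U(t,y)=\frac{(\varrho+t)^s(t-s\varrho)}{2^s(1-s)},\qquad\varrho=\sqrt{t^2+y^2},
\end{equation}
whose trace is $t_+^{1+s}$. For $p,\xi\in\R^q$ we write $U_p(\xi,y)=|p|\,U(p\cdot\xi/|p|,y)$, with $U_0=0$. Suppose that $X_1,\dots,X_q$ are linearly independent on $\Sigma$. We then fix a smooth left inverse $A(z)$ of the $n\times q$ matrix $(X_1(z),\dots,X_q(z))$ and define horizontal coordinates at $z=(x_0,0)$ by
\begin{equation}\label{ell}
\ell_z(x,y)=A(z)(x-x_0)\in\R^q.
\end{equation}

\begin{theorem}\label{th2}
Assume \eqref{fields}-\eqref{hor} and that $X_1,\dots,X_q$ are linearly independent on $\Sigma$. Let $u$ solve \eqref{obs}. There is a map $p:\Gamma\to\R^q$ with the following properties, for every $\gamma\in(0,1-s)$ and every compact $K\subset O$.
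\begin{itemize}
\item[i)] If $z\in\Gamma\cap K$, $\zeta=(x,y)$, $y\ge0$ and $d(z,\zeta)\le1/c$, then
\[
|u(\zeta)-U_{p(z)}(\ell_z(\zeta),y)|\le cM\,d(z,\zeta)^{1+s+\gamma}.
\]
\item[ii)] If $z,z'\in\Gamma\cap K$, then $|p(z)|\le cM$ and $|p(z)-p(z')|\le cM\,d(z,z')^\gamma$.
\item[iii)] If $p(z_0)\ne0$, then there are a neighborhood $V$ of $z_0$ and $F\in\cC_X^{1,\gamma}(V)$, with $(X_1F,\dots,X_qF)\neq0$ in $V$, such that
\[
\{u>0\}=\{F>0\}\quad\text{and}\quad\Gamma=\{F=0\}\qquad\text{within }\Sigma\cap V.
\]
\end{itemize}
\end{theorem}

Thus $\Gamma$ splits into two parts. The regular set $\{p\ne0\}$ is relatively open, it is an intrinsic $C^{1,\gamma}$ hypersurface of $\Sigma$, and $u$ vanishes there exactly to order $1+s$. At the remaining points $u$ vanishes to every order less than two. The exponent in Theorem \ref{th1} is optimal: on any Carnot group, if $y$ and $\xi_1$ are two of the first layer coordinates, then $U(\xi_1,y)$ is a solution.

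The two theorems have the following consequences.

\begin{theorem}[Signorini problem]\label{th3}
Let $Y=\{Y_0,\dots,Y_q\}$ be smooth H\"ormander vector fields in $\R^{n+1}$, let $\Omega$ be a smooth domain, and let $z_0\in\partial\Omega$ be a point where some $Y_i$ is transversal to $\partial\Omega$. Let $\varphi\in C^{1,1}(\partial\Omega)$ and $f\in L^\infty(\Omega)$. Suppose that $u$ minimizes $\int_\Omega(|Yu|^2-2fu)$, with respect to perturbations supported near $z_0$, under the constraint $u\ge\varphi$ on $\partial\Omega$. Then $u\in\cC_Y^{1,1/2}(\overline\Omega\cap V)$ for a neighborhood $V$ of $z_0$. If the $Y_i$ are linearly independent, then Theorem \ref{th2}, with $s=1/2$, applies to $u-\varphi$ in suitable smooth coordinates.
\end{theorem}

\begin{theorem}[Fractional obstacle problem]\label{th4}
Let $X_1,\dots,X_q$ be smooth H\"ormander vector fields in $\R^n$ and let $\mathcal A$ be the Friedrichs extension of $\sum X_j^*X_j$, for instance the non-negative sub-Laplacian of a Carnot group. Let $\Omega\subset\R^n$ be open and let $\varphi,X_i\varphi,X_iX_j\varphi\in L^\infty(\Omega)$. Suppose that $u\in\operatorname{Dom}\mathcal A^{s/2}$ minimizes $\|\mathcal A^{s/2}u\|_{L^2}$, with respect to perturbations compactly supported in $\Omega$, under the constraint $u\ge\varphi$ in $\Omega$. Then $u\in\cC^{1,s}_{X,\mathrm{loc}}(\Omega)$. If the $X_j$ are linearly independent, then the conclusions of Theorem \ref{th2} on $\{y=0\}$ hold for $u-\varphi$.
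\end{theorem}

We first recall what is known in the Euclidean case. For the Signorini problem, $C^{1,\alpha}$ regularity is due to Caffarelli \cite{C79}, the optimal exponent to Athanasopoulos and Caffarelli \cite{AC}, and the regularity of the free boundary to Athanasopoulos, Caffarelli and Salsa \cite{ACS}. For the fractional Laplacian, Silvestre \cite{S} obtained almost optimal regularity. Caffarelli, Salsa and Silvestre \cite{CSS} then proved the Euclidean case of Theorem \ref{th4}, using the extension of \cite{CS} and Almgren's frequency formula. Methods which avoid a monotonicity formula for the equation itself were developed by Andersson \cite{A} for the Lam\'e system, by R\"uland and Shi \cite{RuS} for H\"older coefficients, and in \cite{CRS}, \cite{FRS} for integro-differential operators.

In the subelliptic setting the existing theory mainly concerns thick obstacles. Optimal regularity was proved by Danielli, Garofalo and Salsa \cite{DGS} on Carnot groups, by Frentz \cite{F} for parabolic non-divergence operators, and by Magnani and Minne \cite{MM} without a sign condition. The free boundary was studied in step two in \cite{DGP}. For fractional obstacle problems on the Heisenberg group, Piccinini \cite{P} proved H\"older continuity. We know of no earlier result giving the optimal exponent, or regularity of the free boundary, for a thin or fractional obstacle problem on a non-commutative group. The route of \cite{CSS} meets a well known obstruction: already for harmonic functions on the Heisenberg group, the monotonicity of the frequency in \cite{GL}, \cite{GR} requires additional hypotheses on the solution.

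Our method starts from the main idea of \cite{F}, which goes back to Caffarelli, Karp and Shahgholian \cite{CKS}. Let $S_k$ denote the supremum norm on an intrinsic cylinder of radius $2^{-k}$. In \cite{F} one subtracts an intrinsic Taylor polynomial $P$ of the obstacle and proves
\[
S_{k+1}(u-P)\le\max\Big(c\,2^{-(k+1)\kappa},\ \max_{0\le j\le k}2^{-(k+1-j)\kappa}S_j(u-P)\Big)
\]
by blowing up at a scale where this fails. For a thin obstacle this cannot be done directly at $\kappa=1+s$, since $U$ is an entire solution with exactly that growth. We therefore take $1+s<\kappa<\kappa'<2$ and let the subtracted function range over a nonlinear class $\cM_k$ of multiples, rotations and translates of $U$. We set
\begin{equation}\label{Ek}
E_k=\inf_{m\in\cM_k}\ \max_{0\le j\le k}2^{-(k-j)\kappa'}S_j(u-m)
\end{equation}
and prove that
\begin{equation}\label{dyadic}
E_{k+1}\le\max\big(c\,2^{-(k+1)\kappa},\,2^{-\kappa}E_k\big).
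\end{equation}
A blow-up limit solves either the thin obstacle problem or its linearization, on a Carnot group. All non-horizontal directions have degree at least two, and we show that a limit of subquadratic growth is therefore constant in those directions. This reduces the classification of limits to the Euclidean one.

The alternative between a nonlinear and a linearized limit is in the spirit of \cite{A}, \cite{RuS}, and the use of Liouville theorems with controlled growth follows \cite{RoS}. Our treatment of vertical directions is a version of the difference quotient method of H\"ormander \cite{H} and Capogna \cite{Cap}. Compactness arguments at a non-characteristic boundary were used for the Dirichlet problem in \cite{BGM}.

Section 2 introduces weak solutions, the rescaling and the classes $\cM_k$. Section 3 states the results that we quote and proves three auxiliary estimates. Section 4 contains the Liouville theorem and the proof of \eqref{dyadic}. Theorems \ref{th1} and \ref{th2} are proved in Sections 5 and 6, and Theorems \ref{th3} and \ref{th4} in Section 7. Section 8 discusses the scope of the results.

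\section{Preliminaries}

\subsection{Function spaces and weak solutions}\label{SecWeak}

A function belongs to $\cC_X^{1,\sigma}$ if it and its derivatives along the integral curves of the $X_i$ are bounded and $\sigma$-H\"older continuous with respect to $d$. For functions on $\Sigma$ only $X_1,\dots,X_q$ are used.

We let $H_X^1$ be the space of $u\in L^2(\mu)$ with $Xu\in L^2(\mu)$. The word \emph{local} always allows sets reaching $\{y=0\}$. Since $y^{-a}$ is integrable near $0$, such a $u$ has a trace $\lim_{y\to0}u(x,y)$ for a.e.\ $x$. The trace is controlled in $L^2_{\mathrm{loc}}$ by the $L^2(\mu)$ norms of $u$ and $\partial_yu$. A \emph{test function} is an element of $H^1_X$ which vanishes outside a compact subset of $O^+\cup\Sigma$. For test functions, integration by parts in $y$ gives
\begin{equation}\label{hardy}
\int y^{s-1}|\phi|\,d\mu\le\frac1{1-s}\int y^s|\partial_y\phi|\,d\mu.
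\end{equation}
We can therefore allow right-hand sides with $|f|\le cy^{s-1}$. We put
\[
\cE(u,\phi)=\int\big(Xu\cdot X\phi+(b\cdot Xu)\phi\big)\,d\mu.
\]

\begin{definition}\label{def}
For $x\in\Sigma$ let $I(x)$ be one of the cones $[0,\infty)$, $\R$, $\{0\}$. A function is admissible if its trace lies in $I(x)$ for a.e.\ $x$. An admissible $u\in H^1_{X,\mathrm{loc}}$ is a solution with right-hand side $f$ if
\[
\cE(u,\phi)\ge\int f\phi\,d\mu
\]
for all test functions $\phi$ such that $u+\phi$ is admissible. The choices $I\equiv[0,\infty)$, $I\equiv\R$ and $I\equiv\{0\}$ define the problems {\rm(S)}, {\rm(N)} and {\rm(D)}. Problem \eqref{obs} is {\rm(S)}.
\end{definition}

If $u+\phi$ is admissible, so is $u+\theta\phi$ for any smooth $0\le\theta\le1$. Hence a problem posed with the measure $J\,d\mu$, where $J>0$ is smooth, is equivalent to one posed with $d\mu$ and with $b-X\log J$ in place of $b$.

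For a solution to (S), let $\Sigma_D$ be the set of points near which the trace vanishes a.e., and let $\Sigma_N$ be the set of points near which it is bounded below by a positive constant. These sets are open and disjoint. Clearly $u$ solves (D) near $\Sigma_D$. Using bounded test functions and then truncation, $u$ solves (N) near $\Sigma_N$. We define $\Gamma=\Sigma\setminus(\Sigma_D\cup\Sigma_N)$. This agrees with the definition in Section 1 once the trace is known to be continuous.

\subsection{Lifting and homogeneous Lie groups}

All our statements are local. By the lifting theorem of Rothschild and Stein \cite{RS}, near a given point there are fields $\tilde X_i=X_i+\lambda_i\cdot\partial_h$, in additional variables $h$, which are free up to some step and span at that step. Using the flow of $\tilde X_0$ from $\{y=0\}$ to change the variables $h$, we may assume that $\tilde X_0=\partial_y$.

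If $\phi$ is a lifted test function and $\bar\phi=\int\phi\,dh$, then
\[
X_i\bar\phi=\int(\tilde X_i\phi+\phi\operatorname{div}_h\lambda_i)\,dh.
\]
We let $h$ range over a set of measure at most one, so that $u+\bar\phi$ is admissible whenever $u+\phi$ is. A solution $u$, viewed as independent of $h$, thus solves the lifted problem with coefficients $b_i+\operatorname{div}_h\lambda_i$. Subunit curves can be lifted and projected, so small lifted balls project onto balls of the same radius.

\emph{Until the end of Section 5 we therefore assume that the fields are free.} In particular they are linearly independent, and $\ell_z$ is given by \eqref{ell} for any choice of $A$. If the original fields are already independent, we keep the original $\ell_z$, which does not involve $h$.

We use the approximation theorem of \cite{RS} and the ball-box theorem of \cite{NSW} in the following form; see also \cite[Section 3]{BZ}. There are a Carnot group $\G$, with layers $V_1,V_2,\dots$, dilations $\delta_r$ and left invariant generators $Z_0,\dots,Z_q$, and a basis $\{Z_I\}$ of commutators of length $|I|\geq1$, with two properties. First, in the coordinates
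\[
(\xi_I)\mapsto\exp\Big(\sum r^{|I|}\xi_IX_I\Big)(z)
\]
the fields $rX_i$ converge to $Z_i$ in $C^\infty_{\mathrm{loc}}$ as $r\to0$, locally uniformly in $z$. Second, the image of the unit cube lies between $B_d(z,r/c)$ and $B_d(z,cr)$.

Every $X_I$ other than $X_0$ annihilates $y$. For $z\in\Sigma$, these coordinates therefore identify $\Sigma$ with the subgroup $\W=\{\xi_0=0\}$. We write points of $\G$ as $\xi\circ\exp(yZ_0)$ with $\xi=(\xi',\xi'')\in\W$, where $\xi'\in\R^q$ is the first layer. In the coordinates $(\xi,y)$, Lebesgue measure is a Haar measure and
\begin{equation}\label{Z}
Z_0=\partial_y,\qquad Z_j=\partial_{\xi_j}+\sum_{|I|\ge2}p_{jI}(\xi,y)\partial_{\xi_I}.
\end{equation}
By homogeneity, $p_{jI}$ does not depend on $\xi_I$. Left translations by elements of $\W$ preserve $y$, $\mu$ and the $Z_i$. We set
\[
\|\xi\|=\max_I|\xi_I|^{1/|I|},\qquad D_R=\{\xi\in\W:\|\xi\|<R\},\qquad C_R=D_R\times(0,R),
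\]
\[
\|w\|_R^2=\frac1{\mu(C_R)}\int_{C_R}w^2\,d\mu,\qquad S_k(w)=\sup_{C_{2^{-k}}}|w|,
\]
where suprema are essential suprema.

For $z\in\Sigma$ let $\Xi_{z,r}(\xi,y)$ be the point at height $ry$ above $\exp(\sum r^{|I|}\xi_IX_I)(z)$. Let $C_r(z)$ and $D_r(z)$ be the images of $C_1$ and $D_1$. They are comparable to $B_d(z,r)\cap O^+$ and $B_d(z,r)\cap\Sigma$. If $u$ is a solution, then $u\circ\Xi_{z,r}$ solves the same problem with right-hand side $r^2f\circ\Xi_{z,r}$, for the fields $X^{z,r}=r\,\Xi_{z,r}^*X$ and coefficients $b^{z,r}$. These fields have the form \eqref{fields}. The Jacobian is absorbed in $b^{z,r}$ as in Subsection \ref{SecWeak}. Up to a constant factor it is a smooth positive function of $\delta_r\xi$, so $b^{z,r}=O(r)$. With $\ell^{z,r}=r^{-1}\ell_z\circ\Xi_{z,r}$, the smooth dependence of flows on vector fields gives
\begin{equation}\label{conv}
(X^{z,r},b^{z,r},\ell^{z,r})\to(Z,0,\xi')\quad\text{in }C^\infty_{\mathrm{loc}}\text{ as }r\to0,
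\end{equation}
uniformly for $z$ in a fixed compact set.

We call such a triple, with $r\le r_0$, a \emph{normalized system}, and denote it by $(X,b,\ell)$. It satisfies $\ell(0)=0$, $\partial_y\ell=0$ and $X_i\ell_j(0)=\delta_{ij}$. Rescaling it by $\delta_t$ replaces $r$ by $rt$, and $|\ell|\le cR$ on $D_R$ whenever $Rr\le r_0$. We choose $r_0$ so small that, for all normalized systems, H\"ormander's condition holds uniformly on $\overline{C_4}$, the set $\ell(D_1)$ contains $\{|p|\le3/4\}$, and $|b|$ is as small on $C_4$ as is needed below.

\subsection{Function classes for the three problems}

Call a function $m$ \emph{tame} if it is smooth for $y>0$, if $m$ and $y^a\partial_ym$ are continuous up to $y=0$, and if $X_1m,\dots,X_qm$ and $y^{1-s}\cL m$ are locally bounded. Integration by parts over $\{y>\delta\}$, with $\delta\to0$, gives
\begin{equation}\label{green}
\cE(m,\phi)=-\int\phi\,\cL m\,d\mu+\int_{\{y=0\}}\phi\,\cN m
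\end{equation}
for every test function $\phi$. Differentiating \eqref{U} we find
\begin{equation}\label{Ufacts}
\partial_tU=\frac{1+s}{2^{s}}(\varrho+t)^s,\qquad -y^a\partial_yU=\frac{s(1+s)}{2^s(1-s)}(\varrho-t)^{1-s}.
\end{equation}
It follows that $\partial_t^2U+y^{-a}\partial_y(y^a\partial_yU)=0$, that $\cN U=c_st_-^{1-s}$ with $c_s>0$, and that
\begin{equation}\label{Ubounds}
|\partial_t^2U|\le cy^{s-1},\qquad|\partial_tU|+|\partial_yU|\le c\varrho\,y^{s-1}.
\end{equation}

\begin{definition}
Given a normalized system and $k\ge0$, we associate with each problem a class $\cM_k$ and an exponent $\bar\kappa$:
\[
\begin{array}{lll}
{\rm(N)}&\{\alpha+p\cdot\ell:\ \alpha\in\R,\ p\in\R^q\},&\bar\kappa=2,\\[2pt]
{\rm(D)}&\{\beta y^{2s}:\ \beta\in\R\},&\bar\kappa=\min\{2,1+2s\},\\[2pt]
{\rm(S)}&\{\alpha U(e\cdot\ell-\tau,y):\ \alpha\ge0,\ |e|=1,\ |\tau|\le2^{-k-3}\},&\bar\kappa=2.
\end{array}
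\]
\end{definition}

Since $\ell(D_1)$ contains a fixed ball, we have
\begin{equation}\label{lin}
|\alpha|+|p|+|\beta|\le c\,S_0(\alpha+p\cdot\ell+\beta y^{2s}).
\end{equation}
The corresponding fact for (S) reads as follows.

\begin{lemma}\label{param}
Let $m=\alpha U(e\cdot\ell-\tau,y)$ and $m'=\alpha'U(e'\cdot\ell-\tau',y)$, where $\alpha,\alpha'\ge0$, $|e|=|e'|=1$ and $|\tau|,|\tau'|\le1/4$. Put $\sigma=|\alpha e-\alpha'e'|+|\alpha\tau-\alpha'\tau'|$. Then
\[
c^{-1}\sup_{C_1}|m-m'|\le\sigma\le c\sup_{D_1}|m-m'|.
\]
\end{lemma}

\noindent\textbf{Proof.} We may assume $1=\alpha\ge\alpha'$. Then $1-\alpha'+|e-e'|+|\tau-\tau'|\le c\sigma$, and the first inequality follows from \eqref{Ufacts}. For the second we may assume that $\varepsilon=\sup_{D_1}|m-m'|$ is small, because $\sigma\le3$. Regard both traces as functions of $p=\ell$. On the ball $|p-e/2|\le1/8$ they are bounded below by a positive constant. Their powers $1/(1+s)$ are therefore affine there and differ by at most $c\varepsilon$. With $\lambda=(\alpha')^{1/(1+s)}$ this gives $|e-\lambda e'|+|\tau-\lambda\tau'|\le c\varepsilon$. Hence $1-\lambda\le c\varepsilon$ and $\sigma\le c\varepsilon$.\hfill$\Box$

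\begin{lemma}\label{error}
Each $m\in\cM_k$ is tame and solves the corresponding problem with right-hand side $-\cL m$. Moreover, for $2^{-k}\le r\le1$,
\[
|\cL m|\le c\,S_0(m)\,r^{\bar\kappa-1-s}y^{s-1}\quad\text{in }C_r.
\]
\end{lemma}

\noindent\textbf{Proof.} For (N) we have $|\cL m|\le c|p|\le c|p|r^{1-s}y^{s-1}$. For (D) we have $|\cL m|\le c|\beta|y^{2s-1}\le c|\beta|r^sy^{s-1}$. For (S), with $\lambda=e\cdot\ell-\tau$,
\begin{equation}\label{LU}
\cL m=\alpha\Big[\Big(\sum_{j=1}^q(X_j\lambda)^2-1\Big)\partial_t^2U+(\cL\lambda)\,\partial_tU-b_0\,\partial_yU\Big].
\end{equation}
The coefficient of $\partial_t^2U$ vanishes at the origin, so \eqref{Ubounds} gives $|\cL m|\le c\alpha ry^{s-1}$. By \eqref{lin} and Lemma \ref{param}, the numbers $|p|$, $|\beta|$, $\alpha$ are at most $cS_0(m)$. The first assertion now follows from \eqref{green} and \eqref{Ufacts}.\hfill$\Box$

\section{Estimates for Weighted Operators of H\"ormander type}

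We begin with three known results. The first is H\"ormander's subelliptic estimate \cite{H}; see also \cite{BB}.

\begin{lemma}\label{subell}
Let $X$ be smooth H\"ormander vector fields near a compact set $K$. There are $\epsilon,c>0$ such that $\|w\|_{H^\epsilon}\le c(\|Xw\|_{L^2}+\|w\|_{L^2})$ for all $w$ supported in $K$. The constants are uniform over families which are bounded in $C^\infty$ and satisfy H\"ormander's condition uniformly.
\end{lemma}

The second is the standard interior estimate, a consequence of the bounds for the fundamental solution and its derivatives; see \cite{RS}, \cite{NSW}, \cite{BB}.

\begin{lemma}\label{interior}
Let $s=1/2$, so that $\cL$ has smooth coefficients in $O$. If $\zeta$ lies in a compact subset of $O$ and $r$ is small, then
\[
r\sup_{B_d(\zeta,r)}|Xw|+r^{3/2}[Xw]_{1/2,B_d(\zeta,r)}\le c\sup_{B_d(\zeta,2r)}\big(|w|+r^2|\cL w|\big).
\]
Here $[\,\cdot\,]_{1/2}$ is the H\"older seminorm with respect to $d$.
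\end{lemma}

The third is the Euclidean theory of \cite{CSS}. See also \cite[Section 2]{FS} for the local formulation, and \cite{Car} for the absence of homogeneities between $1+s$ and $2$.

\begin{theorem}\label{euclid}
Let $v\not\equiv0$ solve {\rm(S)} in $\R^q\times(0,\infty)$, with $X=\nabla$, $b=0$, $f=0$. Then $v$ is continuous up to $y=0$ and the following holds.
\begin{itemize}
\item[i)] If $0\in\Gamma$, then the frequency $N(r)=r\int_{B_r^+}y^a|\nabla v|^2\big/\int_{(\partial B_r)^+}y^av^2$ is non-decreasing and $N(0^+)\ge1+s$. It is constant only if $v$ is homogeneous.
\item[ii)] If $v$ is homogeneous of a degree in $[1+s,2)$, then $v=U_p$ for some $p\in\R^q$.
\end{itemize}
\end{theorem}

\subsection{Auxiliary technical estimates}

\begin{lemma}\label{comp}
Consider either $(Z,0)$ and any $R>0$, or $(X^{z,r},b^{z,r})$ and $Rr\le r_0$. Let $u_1,u_2$ be solutions in $C_{2R}$, for the same cones $I(x)$, whose right-hand sides satisfy $|f_1-f_2|\le\Lambda y^{s-1}$. Then $w=u_1-u_2$ satisfies
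\[
\sup_{C_R}|w|+R\|Xw\|_R\le c\big(\|w\|_{2R}+\Lambda R^{1+s}\big).
\]
In particular this applies with $u_2=0$ and $f_2=0$.
\end{lemma}

\noindent\textbf{Proof.} By scaling we take $R=1$. We first show that, for some $p>2$,
\begin{equation}\label{sob}
\|\phi\|_{L^p(\mu)}\le c\|X\phi\|_{L^2(\mu)}
\end{equation}
for test functions in $C_2$. Let $\|X\phi\|_{L^2(\mu)}=1$. The Cauchy-Schwarz inequality on vertical lines gives
\begin{equation}\label{slice}
\sup_y\int\phi(\xi,y)^2\,d\xi\le c.
\end{equation}
Let $\{\theta_j(y)\}$ be a dyadic partition of unity, with $y\approx2^{-j}$ on the support of $\theta_j$. By \eqref{slice}, $\|\theta_j\phi\|_{L^2(\mu)}\le c2^{-j(1-s)}$. By Lemma \ref{subell} and the Euclidean Sobolev embedding, $\|\theta_j\phi\|_{L^{p_0}(\mu)}\le c2^{2j}$ for some $p_0>2$. Interpolating with $p$ close to $2$ and summing over $j$ we obtain \eqref{sob}.

Let $\psi$ be a test function which lies pointwise between $0$ and a fixed positive multiple of $w$. For small $t>0$, the functions $u_1-t\psi$ and $u_2+t\psi$ lie between $u_1$ and $u_2$, so they are admissible. Adding the two variational inequalities,
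\begin{equation}\label{mono}
\cE(w,\psi)\le\Lambda\int y^{s-1}|\psi|\,d\mu.
\end{equation}
Taking $\psi=\eta^2w$ for a cutoff $\eta$, and using \eqref{hardy}, we get the bound for $Xw$.

Next take $\psi=\phi\min\{1,w^+/\delta\}$, where $\phi\ge0$ is a bounded test function. Discarding a non-negative term and letting $\delta\to0$, we find $\cE(w^+,\phi)\le\Lambda\int y^{s-1}\phi\,d\mu$. Since $b$ is small,
\begin{equation}\label{power}
\cL y^{1+s}\ge\tfrac12(1-s^2)y^{s-1},\qquad\cN y^{1+s}=0.
\end{equation}
Thus $h=w^++c\Lambda y^{1+s}$ satisfies $\cE(h,\phi)\le0$ for all test functions $\phi\ge0$. Moser's iteration, based on \eqref{sob}, gives $\sup_{C_1}h\le c\|h\|_2$. The same argument applies to $w^-$.\hfill$\Box$

\begin{lemma}\label{compact}
Let $(X^i,b^i)$ be normalized systems with radii tending to zero. Assume that $v_i$ and $X^iv_i$ are bounded in $L^2_{\mathrm{loc}}(\mu)$. Then, along a subsequence, $v_i\to v$ strongly and $X^iv_i\to Zv$ weakly in $L^2_{\mathrm{loc}}(\mu)$, and the traces converge weakly in $L^2_{\mathrm{loc}}$. If the $v_i$ solve one of {\rm(S)}, {\rm(N)}, {\rm(D)}, with $y^{1-s}f_i\to0$ locally uniformly, then $v$ solves the same problem for $(Z,0)$ with $f=0$.
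\end{lemma}

\noindent\textbf{Proof.} Lemma \ref{subell} gives compactness in $\{y>\delta\}$. By \eqref{slice}, the integral of $v_i^2\,d\mu$ over $C_R\cap\{y<\delta\}$ is at most $c_R\delta^{1+a}$. The convergence statements follow. Since the constraints are convex, admissibility passes to the limit.

Let $\phi$ be an admissible test function all of whose Euclidean first derivatives lie in $L^2(\mu)$. Then $v_i+\phi$ is admissible and $X^i\phi\to Z\phi$ strongly, so $\cE(v,\phi)\ge0$. This extends to all admissible test functions in $H_Z^1$. Indeed, averaging left translates by $\W$ against a smooth approximate identity commutes with $Z$, preserves admissibility and produces functions which are smooth in $\xi$.

For a cutoff $0\le\eta\le1$, the function $v_i-\eta v_i$ is admissible. Weak lower semicontinuity therefore gives $\cE(v,\eta v)\le0$. Finally, if $v+\phi$ is admissible and $\eta=1$ on the support of $\phi$, then
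\[
\cE(v,\phi)=\cE(v,\eta(v+\phi))-\cE(v,\eta v)\ge0.\eqno\Box
\]

\begin{lemma}\label{barrier}
For a normalized system, let $u$ solve {\rm(S)} in $C_1$ and let $m$ be tame. Assume that $|u-m|\le\varepsilon$ and $|f+\cL m|\le\varepsilon y^{s-1}$ in $C_1$.
\begin{itemize}
\item[i)] There is $c$ such that, if $m=0$ and $\cN m\ge c\varepsilon$ on $D_1$, then $u=0$ on $D_{1/4}$.
\item[ii)] Suppose that $0\in\Gamma(u)$ and $\alpha\ge0$. If $m=\alpha$ or $m=-\alpha y^{2s}$, then $\alpha\le c\varepsilon$. If $m=\alpha U(e\cdot\ell-\tau,y)$ with $|e|=1$ and $\tau\in\R$, then $\alpha\min\{1,|\tau|\}^{1+s}\le c\varepsilon$.
\end{itemize}
\end{lemma}

\noindent\textbf{Proof.} i) Let $\chi(\xi)\ge0$ be smooth, with $\chi=0$ on $D_{1/4}$ and $\chi=1$ outside $D_{1/2}$. Put
\[
\psi=\chi+B(2y^{2s}-y^{1+s}).
\]
By \eqref{power} and the smallness of $b$, we can fix $B\ge4$ so that $\cL\psi\le-y^{s-1}$ in $C_1$. Also $\cN\psi=-4sB$, and $\psi\ge1$ in $C_1\setminus C_{1/2}$. If $\cN m\ge4sB\varepsilon$, then \eqref{green} shows that $\bar m=m+\varepsilon\psi$ satisfies $\cE(\bar m,\phi)\ge\int f\phi\,d\mu$ for test functions $\phi\ge0$.

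Now $w=(u-\bar m)^+$ is a test function, and $u-w=\min\{u,\bar m\}$ is admissible. Hence $\cE(u,w)\le\int fw\,d\mu\le\cE(\bar m,w)$, that is, $\cE(w,w)\le0$. By \eqref{sob} and the smallness of $b$ we get $w=0$. Since $\bar m=0$ on $D_{1/4}$, i) follows.

ii) As $0\notin\Sigma_N$, we have $m(0)\le\varepsilon$. This settles the cases $m=\alpha$ and $\tau\le0$. As $0\notin\Sigma_D$, part i) settles the case $m=-\alpha y^{2s}$. If $\tau>0$, choose $t\le 1$ comparable to $\min\{1,\tau\}$ so that $|\ell|\le\tau/2$ on $D_t$. On $D_1$ the function $m\circ\delta_t$ vanishes and $\cN(m\circ\delta_t)\ge c^{-1}\alpha\tau^{1-s}t^{2s}$. Part i), applied to $u\circ\delta_t$, gives $\alpha\tau^{1-s}t^{2s}\le c\varepsilon$.\hfill$\Box$

\section{Estimates for the thin obstacle problem}

Given a unit vector $e\in\R^q$, let (M) denote the mixed problem on $\G$ in which $I=\{0\}$ where $e\cdot\xi'\le0$ and $I=\R$ where $e\cdot\xi'>0$. It is the linearization of (S) at $U(e\cdot\xi',y)$. In this section we prove the following two lemmas.

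\begin{lemma}\label{liouville}
Let $1<\kappa<2$. Let $v$ be a solution in $\G\cap\{y>0\}$, for $(Z,0)$ and $f=0$, such that $\sup_{C_R}|v|\le cR^\kappa$ for $R\ge1$. According to the problem which it solves, $v$ has the following form.
\begin{itemize}
\item[{\rm(N)}] $v=\alpha+p\cdot\xi'$.
\item[{\rm(D)}] $v=(\beta+p\cdot\xi')y^{2s}$, where $p=0$ if $\kappa<1+2s$.
\item[{\rm(M)}] $v=\beta_1U(e\cdot\xi',y)+(\beta_0+\omega\cdot\xi')\,\partial_tU(e\cdot\xi',y)$, where $\omega\perp e$.
\item[{\rm(S)}] $v=\alpha$, $v=-\alpha y^{2s}$ or $v=\alpha U(e\cdot\xi'-\tau,y)$, where $\alpha\ge0$, $|e|=1$, $\tau\in\R$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{main}
For a normalized system, let $u$ solve {\rm(N)}, {\rm(D)} or {\rm(S)} in $C_1$, with $|u|\le1$ and $|f|\le1$. In case {\rm(S)} assume that $0\in\Gamma(u)$. Let $1+s<\kappa<\bar\kappa$. Then there is $m\in\cM_0$, of the form $U_p(\ell,y)$ in case {\rm(S)}, such that
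\[
\sup_{C_r}|u-m|\le cr^\kappa,\qquad0<r\le1.
\]
The constant $c$ is the same for all normalized systems.
\end{lemma}

\subsection{Proof of Lemma \ref{liouville}}

By hypoellipticity $v$ is smooth for $y>0$. For $w\in\W$ we put $\Delta_wh(g)=h(w\circ g)-h(g)$.

\medskip\noindent\textbf{Step 1.} We show that $v$ depends only on $(\xi',y)$. Let $\G_j=\exp(V_j\oplus V_{j+1}\oplus\cdots)$. We prove by descending induction on $j\ge2$ that $v$ is invariant under left translations by $\G_j$. Assume invariance under $\G_{j+1}$ and let $w=\exp Y$ with $Y\in V_j$, $Y\neq0$.

Let $h\in H^1_{Z,\mathrm{loc}}$ be smooth for $y>0$ and invariant under $\G_{j+1}$. We claim that
\begin{equation}\label{diff}
\|\Delta_wh\|_R\le c\|w\|\,\|Zh\|_{cR}\qquad\text{if }\|w\|\le R.
\end{equation}
Since $w$ is central modulo $\G_{j+1}$, we have $h(w\circ g)=h(g\circ w)$. Join $0$ to $w$ by a subunit curve $\sigma$ of length $L\le c\|w\|$. If $y(g)\ge2L$, then $y$ is comparable to $y(g)$ along $g\circ\sigma$, and
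\[
|\Delta_wh(g)|^2\le L\int_0^L|Zh(g\circ\sigma(t))|^2\,dt.
\]
Right translations preserve Lebesgue measure, so this controls the part of the norm where $y\ge2L$. For the remaining part we use the one-dimensional inequality
\[
\int_0^{2L}H^2y^a\,dy\le c\int_{2L}^{4L}H^2y^a\,dy+cL^2\int_0^{4L}(\partial_yH)^2y^a\,dy,
\]
which follows from Cauchy-Schwarz since $|a|<1$. We apply it to $H=\Delta_wh$ and note that $\partial_yH=\Delta_wZ_0h$. This proves \eqref{diff}.

Translation by $w$ preserves $\xi'$, so $v(w\circ\cdot)$ solves the same problem as $v$, in all four cases. Moreover $\Delta_wv$ is invariant under the normal subgroup $\G_{j+1}$. Lemma \ref{comp} and \eqref{diff}, used alternately, give for $R\ge\max\{1,\|w\|\}$
\begin{equation}\label{chain}
\begin{aligned}
\|Zv\|_R&\le cR^{\kappa-1},&\|\Delta_wv\|_R&\le c\|w\|R^{\kappa-1},\\
\|Z\Delta_wv\|_R&\le c\|w\|R^{\kappa-2},\qquad&\|\Delta_w^2v\|_R&\le c\|w\|^2R^{\kappa-2}.
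\end{aligned}
\end{equation}
Put $w_l=\exp(2^lY)$. Then $\|w_l\|=2^{l/j}\|w\|$ and $\Delta_{w_{l+1}}=2\Delta_{w_l}+\Delta_{w_l}^2$, whence
\[
\Delta_wv=2^{-k}\Delta_{w_k}v-\sum_{l=0}^{k-1}2^{-l-1}\Delta_{w_l}^2v.
\]
For large $R$ let $k$ be the largest integer with $\|w_k\|\le R$. As $j\ge2$, \eqref{chain} yields
\[
\|\Delta_wv\|_R\le c_w\big(R^{\kappa-j}+R^{\kappa-2}\log R\big)\longrightarrow0\qquad\text{as }R\to\infty.
\]
By Lemma \ref{comp}, $\sup_{C_{R/2}}|\Delta_wv|\to0$. Thus $\Delta_wv=0$ and the induction is complete.

Now test with $\phi(\xi',y)\theta(\xi'')$, where $\theta$ is a cutoff. By \eqref{Z} we have $\int Z_j\theta\,d\xi''=0$. Hence $v(\xi',y)$ solves the corresponding Euclidean problem in $\R^q\times(0,\infty)$.

\medskip\noindent\textbf{Step 2.} We treat the linear problems. Let $w,w'\in\R^q$, with $w,w'\perp e$ in case (M). Then $\Delta_w\Delta_{w'}v$ is a solution and, as in \eqref{chain}, $\|\Delta_w\Delta_{w'}v\|_R=O(R^{\kappa-2})$. It vanishes by Lemma \ref{comp}, so $v$ is affine in these directions. In cases (N) and (D) the coefficients are functions $h(y)$ with $(y^ah')'=0$. The boundary condition and the growth bound give the stated forms.

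In case (M), take $e$ as the first coordinate vector and write
\[
v=h_1(\xi_1,y)+\sum_{j=2}^q\xi_jh_j(\xi_1,y).
\]
For $j\ge2$, $h_j$ is a difference of $v$. It therefore solves the planar mixed problem and grows at most like $R^{\kappa-1}$. Then $\xi_jh_j$ is a solution, and hence so is $h_1$.

In polar coordinates $(\varrho,\theta)$, $0<\theta<\pi$, consider
\[
\Theta_k(\theta)=(1+\cos\theta)^sP_k(\cos\theta),\qquad k\ge0,
\]
where $P_k$ are the Jacobi polynomials for the weight $(1-t)^{-s}(1+t)^s$. These functions form a complete orthogonal system in $L^2(\sin^a\theta\,d\theta)$. They satisfy the weighted Neumann condition at $0$ and the Dirichlet condition at $\pi$, and Jacobi's equation gives
\[
-(\sin^a\theta\,\Theta_k')'=(s+k)(s+k+a)\sin^a\theta\,\Theta_k.
\]
The $k$-th coefficient of a planar solution is therefore a combination of $\varrho^{s+k}$ and $\varrho^{s-1-k}$. Local boundedness excludes the second power. By the growth bounds, only $k=0,1$ occur in $h_1$ and only $k=0$ in the other $h_j$. The modes $k=0$ and $k=1$ are multiples of $\partial_tU$ and $U$. This proves the case (M).

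\medskip\noindent\textbf{Step 3.} Let $v$ solve (S). If $\Gamma=\emptyset$, then $v$ solves (N) or (D). Step 2 and the sign conditions on $v$ and $\cN v$ give $v=\alpha$ or $v=-\alpha y^{2s}$.

Otherwise translate so that $0\in\Gamma$, and apply Theorem \ref{euclid}. The logarithmic derivative of the weighted mean of $v^2$ over $(\partial B_r)^+$ is $2N(r)/r$. Hence $1+s\le N(0^+)\le N(\infty)\le\kappa<2$. As usual, the normalized dilates of $v$ at infinity subconverge to a non-zero solution, homogeneous of degree $N(\infty)$. By Theorem \ref{euclid} ii), $N(\infty)=1+s$. Thus $N$ is constant, $v$ is homogeneous, and $v=U_p$.\hfill$\Box$

\subsection{Proof of Lemma \ref{main}}

Fix $\kappa'\in(\kappa,\bar\kappa)$ and define $E_k$ by \eqref{Ek}. Taking $m=0$ shows that $E_k\le1$. We prove \eqref{dyadic} in Steps 1--3 and deduce the lemma in Step 4.

\medskip\noindent\textbf{Step 1.} Suppose that \eqref{dyadic} fails for every $c$. For each $i\in\mathbf N$ we then find a normalized system, a solution $u_i$ as in the lemma, and an integer $k=k_i$ such that
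\[
\varepsilon_i:=E_{k+1}>\max\big(i\,2^{-(k+1)\kappa},\,2^{-\kappa}E_k\big).
\]
Put $r_i=2^{-k_i}$. Then $r_i\to0$ and $r_i^\kappa/\varepsilon_i\to0$. Choose $m_i\in\cM_{k_i}$ for which the maximum in \eqref{Ek} is at most $2^\kappa\varepsilon_i$. We write $\tilde w=w\circ\delta_{r_i}/\varepsilon_i$ and $v_i=\tilde u_i-\tilde m_i$. Then
\begin{equation}\label{growth}
\sup_{C_{2^l}}|v_i|\le2^\kappa2^{l\kappa'},\qquad0\le l\le k_i.
\end{equation}
The rescaled systems $(X^i,b^i,\ell^i)$ converge as in \eqref{conv}.

The case $l=k_i$ of \eqref{growth} gives $S_0(m_i)\le1+2^\kappa\varepsilon_ir_i^{-\kappa'}$, and so
\begin{equation}\label{small}
(1+S_0(m_i))\,r_i^{\bar\kappa}/\varepsilon_i\to0.
\end{equation}
By Lemma \ref{error}, the right-hand sides of $\tilde u_i$ and $\tilde m_i$ are thus $o(1)y^{s-1}$ on each $C_R$. By Lemmas \ref{comp} and \ref{compact} we may assume that $v_i\to v$, where $\sup_{C_R}|v|\le cR^{\kappa'}$ for $R\ge1$.

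\medskip\noindent\textbf{Step 2.} We claim that, along a subsequence, there are $m_i'\in\cM_{k_i+1}$ and a constant $c_*$ such that
\begin{equation}\label{better}
\begin{gathered}
\tilde u_i-\tilde m_i'\to0\quad\text{in }L^2_{\mathrm{loc}}(\mu),\\
\sup_{C_R}|\tilde m_i'-\tilde m_i|\le c_*R^{1+s}\quad\text{for }1\le R\le1/r_i.
\end{gathered}
\end{equation}
In cases (N) and (D), $v$ solves the same linear problem. By Lemma \ref{liouville}, $v=\alpha+p\cdot\xi'$ or $v=\beta y^{2s}$. We obtain $\tilde m_i'$ by adding $\alpha+p\cdot\ell^i$ or $\beta y^{2s}$ to $\tilde m_i$.

In case (S) we have $\tilde m_i=\alpha_iU(e_i\cdot\ell^i-\tau_i,y)$ with $|\tau_i|\le1/8$. We must find $\tilde m_i'$ of the same form, with translation parameter at most $1/16$ in absolute value. Passing to a subsequence, there are two cases.

\textbf{Case 1:} $\alpha_i$ is bounded. By Lemmas \ref{comp} and \ref{compact}, $\tilde u_i$ converges to an entire solution $u_\infty$ to (S) of growth at most $R^{\kappa'}$. It has one of the three forms in Lemma \ref{liouville}. Let $\hat m_i$ be the same expression with $\ell^i$ in place of $\xi'$. By \eqref{conv} and \eqref{LU}, $\hat m_i$ solves (S) with right-hand side $o(1)y^{s-1}$ on $C_2$. Lemma \ref{comp} then gives $\sup_{C_1}|\tilde u_i-\hat m_i|\to0$.

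Since $0\in\Gamma(\tilde u_i)$, Lemma \ref{barrier} ii) shows that $\alpha=0$ in the first two forms and that $\alpha\tau=0$ in the third. Thus $u_\infty=U_p(\xi',y)$ for some $p$. The function $\tilde m_i'=U_p(\ell^i,y)$ satisfies \eqref{better}, since both it and $\tilde m_i$ are $O(R^{1+s})$ on $C_R$.

\textbf{Case 2:} $\alpha_i\to\infty$. By \eqref{growth} and Lemma \ref{barrier} ii), $\tau_i\to0$. We may assume that $e_i\to e$, and we show that $v$ solves (M).

For a cutoff $\eta$, use $-\eta^2v_i$ in the variational inequality for $\tilde u_i$, and use \eqref{green} for $\tilde m_i$. This gives
\[
\cE(v_i,\eta^2v_i)+c_s\alpha_i\int_{\{y=0\}}(e_i\cdot\ell^i-\tau_i)_-^{1-s}\,\eta^2v_i\le o(1).
\]
The first term is bounded. Where the weight in the integral is positive, the trace of $v_i$ equals that of $\tilde u_i$ and is non-negative. Dividing by $\alpha_i$, we conclude that the trace of $v$ vanishes on $\{e\cdot\xi'<0\}$.

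Next let $\phi$ be a bounded test function, with Euclidean first derivatives in $L^2(\mu)$, whose trace is supported in $\{e\cdot\xi'\ge\delta\}$ for some $\delta>0$. On that support, for large $i$, we have $\cN\tilde m_i=0$ and $\tilde u_i\ge\alpha_i(\delta/2)^{1+s}-c_\phi\ge\sup|\phi|$. Hence $\tilde u_i\pm\phi$ are admissible and $\cE(v_i,\phi)\to0$, so $\cE(v,\phi)=0$. Such $\phi$ are dense among the admissible test functions for (M). To see this, truncate, make a small left translation in the direction $e$, and average as in the proof of Lemma \ref{compact}. Thus $v$ solves (M).

Let $\beta_0,\beta_1,\omega$ be given by Lemma \ref{liouville} and set
\[
e_i'=\frac{e_i+\omega/\alpha_i}{|e_i+\omega/\alpha_i|},\qquad
\tilde m_i'=(\alpha_i+\beta_1)\,U\Big(e_i'\cdot\ell^i-\tau_i+\frac{\beta_0}{\alpha_i},\,y\Big).
\]
The translation parameter tends to zero. Since $\omega\perp e$, we have $\alpha_i(e_i'-e_i)\to\omega$. The function $\partial_tU$ is continuous and bounded by $c\varrho^s$. The mean value theorem therefore shows that $\tilde m_i'-\tilde m_i\to v$ locally uniformly, and it gives the bound in \eqref{better}. The claim follows.

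\medskip\noindent\textbf{Step 3.} By \eqref{better} with $R=1/r_i$, \eqref{small} also holds for $m_i'$. Lemmas \ref{error} and \ref{comp} then show that $\tilde u_i-\tilde m_i'\to0$ uniformly on each $C_R$. Since $m_i'$ is a competitor for $E_{k_i+1}=\varepsilon_i$,
\[
1\le\max_{-1\le l\le k_i}2^{-(l+1)\kappa'}\sup_{C_{2^l}}|\tilde u_i-\tilde m_i'|.
\]
By \eqref{growth} and \eqref{better}, the terms with $l\ge l_0$ are at most
\[
2^{\kappa-\kappa'}+c_*2^{-l_0(\kappa'-1-s)}.
\]
This is less than one for a fixed large $l_0$. The finitely many other terms tend to zero as $i\to\infty$. This contradiction proves \eqref{dyadic}.

\medskip\noindent\textbf{Step 4.} By induction, \eqref{dyadic} gives $E_k\le c2^{-k\kappa}$. Choose $m_k\in\cM_k$ with $S_k(u-m_k)\le c2^{-k\kappa}$, so that $S_{k+1}(m_k-m_{k+1})\le c2^{-k\kappa}$.

In case (S) write $m_k=\alpha_kU(e_k\cdot\ell-\tau_k,y)$. Lemma \ref{param}, at the scale $r=2^{-k-1}$, gives
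\[
r^{1+s}|\alpha_ke_k-\alpha_{k+1}e_{k+1}|+r^s|\alpha_k\tau_k-\alpha_{k+1}\tau_{k+1}|\le cr^\kappa.
\]
Hence $\alpha_ke_k$ converges to some $p$, and $\alpha_k\tau_k\to0$ because $\tau_k\to0$. Summing, we get $|\alpha_ke_k-p|\le c2^{-k(\kappa-1-s)}$ and $|\alpha_k\tau_k|\le c2^{-k(\kappa-s)}$. The other half of Lemma \ref{param} gives $S_k(m_k-U_p(\ell,y))\le c2^{-k\kappa}$, as required. In cases (N) and (D) the same summation applies, by \eqref{lin}, because the degrees $0$, $1$ and $2s$ are smaller than $\kappa$.\hfill$\Box$

\section{Proof of Theorem \ref{th1}}

We may assume $M=1$. By Lemma \ref{comp} we have $|u|\le c$ near $K\cap\Sigma$, and Moser's iteration gives the same bound locally in $O^+$. Fix $\kappa$ with $1+s<\kappa<\min\{2,1+2s\}$.

\subsection{Proof of part i)}

We claim that for every $z\in\Sigma$ near $K$ there is $P_z=\alpha_z+p_z\cdot\ell_z+\beta_zy^{2s}$, with bounded coefficients, such that
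\begin{equation}\label{taylor}
\sup_{C_r(z)}|u-P_z|\le cr^{1+s},\qquad0<r\le r_0.
\end{equation}

\textbf{Case 1:} $z\in\Gamma$. Lemma \ref{main}, applied to a multiple of $u\circ\Xi_{z,r_0}$, gives \eqref{taylor} with $P_z=0$, since $U$ is homogeneous of degree $1+s$.

\textbf{Case 2:} $z\notin\Gamma$. Let $r_*\in(0,r_0]$ be the largest radius such that $D_{r_*}(z)\cap\Gamma=\emptyset$. By Case 1 at a nearby point of $\Gamma$, or by boundedness when $r$ is comparable to $r_0$,
\begin{equation}\label{far}
\sup_{C_r(z)}|u|\le cr^{1+s},\qquad r_*\le r\le r_0.
\end{equation}
The connected set $D_{r_*}(z)$ lies in $\Sigma_N$ or in $\Sigma_D$. Hence $r_*^{-1-s}u\circ\Xi_{z,r_*}$ is a bounded solution to (N) or (D), with bounded right-hand side. Lemma \ref{main} provides $P_z$ such that
\[
\sup_{C_r(z)}|u-P_z|\le cr_*^{1+s}(r/r_*)^\kappa\le cr^{1+s},\qquad r\le r_*.
\]
By \eqref{lin}, $|\alpha_z|+r_*|p_z|+r_*^{2s}|\beta_z|\le cr_*^{1+s}$. Therefore $|P_z|\le cr^{1+s}$ on $C_r(z)$ for $r\ge r_*$. Together with \eqref{far} this proves \eqref{taylor}.

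Let now $z,z'\in\Sigma$ be close, and let $r$ be comparable to $d(z,z')$. Since $A$ is smooth,
\begin{equation}\label{shift}
\ell_{z'}=\ell_z+\ell_{z'}(z)+O(r^2)\quad\text{on }B_d(z,cr).
\end{equation}
By \eqref{taylor}, $|P_z-P_{z'}|\le cr^{1+s}$ on $C_r(z)$. Using \eqref{shift} and \eqref{lin} we obtain
\begin{equation}\label{jets}
|\alpha_z-\alpha_{z'}-p_{z'}\cdot\ell_{z'}(z)|+r|p_z-p_{z'}|+r^{2s}|\beta_z-\beta_{z'}|\le cr^{1+s}.
\end{equation}
Thus $z\mapsto\alpha_z$ is continuous, and by \eqref{taylor} it equals the trace of $u$ a.e. Taking $z=\exp(tX_j)(z')$ in \eqref{jets} shows that $X_ju(z')$ exists and is the $j$-th component of $p_{z'}$. The bound for $|p_z-p_{z'}|$ now gives i).

\subsection{Proof of part ii)}

Let $s=1/2$. Away from $\Sigma$ the assertion is Lemma \ref{interior}. Let $\zeta=(x,y)$ with $y>0$ small, and put $z=(x,0)$. On $B_d(\zeta,y/2)\subset O^+$ we have $|u-P_z|\le cy^{3/2}$ and $|\cL(u-P_z)|\le c$. Since $P_z$ is smooth with bounded derivatives, Lemma \ref{interior} gives
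\begin{equation}\label{inner}
|Xu(\zeta)-(\beta_z,p_z)|\le cy^{1/2},\qquad[Xu]_{1/2,B_d(\zeta,y/4)}\le c.
\end{equation}
Let $\zeta'=(x',y')$ with $0\le y'\le y$, and put $z'=(x',0)$. If $d(\zeta,\zeta')<y/4$ we use the second bound in \eqref{inner}. Otherwise $y$, $y'$ and $d(z,z')$ are at most $9d(\zeta,\zeta')$, and we combine the first bound at $\zeta$ and $\zeta'$ with \eqref{jets}. In both cases $|Xu(\zeta)-Xu(\zeta')|\le cd(\zeta,\zeta')^{1/2}$.\hfill$\Box$

\section{Proof of Theorem \ref{th2}}

We assume $M=1$ and put $\kappa=1+s+\gamma<2$. We return to the original variables. Since $u$ and $\ell_z$ do not depend on the lifted variables, estimates for them on lifted cylinders are equivalent to estimates on $d$-balls of comparable radius.

\medskip\noindent\textbf{Step 1.} Part i) and the bound $|p(z)|\le c$ are Lemma \ref{main} for (S). By Lemma \ref{param}, applied at scales tending to zero, $p(z)$ is unique and independent of $\gamma$.

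Let $z,z'\in\Gamma$ be close and write $p(z')=\alpha e$ with $\alpha\geq0$, $|e|=1$. Put $\tau=-e\cdot\ell_{z'}(z)$ and $r=Bd(z,z')$, with $B$ so large that $|\tau|\le r/4$. By i) at both points and by \eqref{shift},
\[
|U_{p(z)}(\ell_z,0)-\alpha U(e\cdot\ell_z-\tau,0)|\le cr^\kappa+cr^{2+s}\quad\text{on }D_r(z).
\]
Lemma \ref{param} at the scale $r$ yields
\begin{equation}\label{whitney}
|p(z)-p(z')|\le cd(z,z')^\gamma,\qquad|p(z')\cdot\ell_{z'}(z)|\le cd(z,z')^{1+\gamma}.
\end{equation}
In particular ii) holds.

\medskip\noindent\textbf{Step 2.} We construct $F$ by Whitney's method. Let $\Gamma'$ be the intersection of $\Gamma$ with a small closed ball about $z_0$, and put $L_z=p(z)\cdot\ell_z$. If $z,z'\in\Gamma'$ and $d(z,z')\le r$, then \eqref{shift} and \eqref{whitney} give
\begin{equation}\label{compat}
|L_z-L_{z'}|+r|X(L_z-L_{z'})|+r^2|X^2L_z|\le cr^{1+\gamma}\quad\text{on }B_d(z,cr).
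\end{equation}
Cover the complement of $\Gamma'$, near $z_0$, by $d$-balls with bounded overlap whose radii $r_j$ are a small fixed fraction of their distance to $\Gamma'$. By \cite{NS} there is a subordinate smooth partition of unity $\{\chi_j\}$ with $r_j|X\chi_j|+r_j^2|X^2\chi_j|\le c$. Let $z_j\in\Gamma'$ be nearest to the $j$-th ball. Define $F=\sum\chi_jL_{z_j}$ off $\Gamma'$ and $F=0$ on $\Gamma'$.

For $z\in\Gamma'$ we have $F-L_z=\sum\chi_j(L_{z_j}-L_z)$ off $\Gamma'$. There \eqref{compat} gives
\[
|F-L_z|\le cd(\cdot,z)^{1+\gamma},\quad|X(F-L_z)|\le cd(\cdot,z)^\gamma,\quad|X^2F|\le cd(\cdot,\Gamma')^{\gamma-1}.
\]
The first bound also holds on $\Gamma'$, by \eqref{whitney}. Hence $F$ is differentiable along the integral curves of all constant linear combinations of the $X_i$, with $XF=(0,p)$ on $\Gamma'$. The other two bounds show that $XF$ is $\gamma$-H\"older continuous.

\medskip\noindent\textbf{Step 3.} Let $p(z_0)=\alpha e$ with $\alpha>0$, $|e|=1$, and put $Y=\sum_{j=1}^qe_jX_j$. This field is tangent to $\Sigma$, and $YF\ge\alpha/2$ near $z_0$. For small $t>0$ let $z_\pm=\exp(\pm tY)(z_0)$, so that $e\cdot\ell_{z_0}(z_\pm)=\pm t+O(t^2)$. By i), $z_+\in\Sigma_N$.

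To see that $z_-\in\Sigma_D$, let $m=U_{p(z_0)}(\ell_{z_0},y)$. Choose $r$ comparable to $t$ so that $e\cdot\ell_{z_0}\le-t/2$ on $D_r(z_-)$, and rescale by $\Xi_{z_-,r}$. Then $m=0$ and $\cN m\ge c^{-1}\alpha t^{1+s}$ on $D_1$. By i) and Lemma \ref{error}, the hypotheses of Lemma \ref{barrier} hold with $\varepsilon=ct^\kappa$. As $\kappa>1+s$, part i) of that lemma applies when $t$ is small.

Fix such a $t$. The sets $\Sigma_D$ and $\Sigma_N$ are open. For $z\in\Sigma$ near $z_0$, the curve $\exp(\sigma Y)(z)$, $|\sigma|\le t$, therefore starts in $\Sigma_D$ and ends in $\Sigma_N$, and so it meets $\Gamma$. Since $F$ is strictly increasing along the curve and vanishes on $\Gamma$, there is exactly one such point, and it is the only zero of $F$ on the curve. By connectedness the curve lies in $\Sigma_D$ where $F<0$ and in $\Sigma_N$ where $F>0$. This proves iii).\hfill$\Box$

\section{Proof of Theorem \ref{th3} and Theorem \ref{th4}}

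\noindent\textbf{Proof of Theorem \ref{th3}.} Since $z_0$ is non-characteristic, the method of characteristics gives a smooth function $y$ near $z_0$ such that $\sum(Y_iy)^2=1$, $y=0$ on $\partial\Omega$ and $y>0$ in $\Omega$. Complete $(Y_0y,\dots,Y_qy)$, as row zero, to a smooth orthogonal matrix $(R_{ij})$, and put $X_i=\sum_jR_{ij}Y_j$. Then $|Xu|=|Yu|$, $X_0y=1$ and $X_jy=0$ for $j\ge1$. H\"ormander's condition, the distance $d$ and the H\"older spaces are unchanged.

In the coordinates given by the flow of $X_0$ from $\partial\Omega$, the fields have the form \eqref{fields}. We absorb the Jacobian in $b$ and extend $\varphi$ independently of $y$. Then $\cL\varphi\in L^\infty$ and $\cN\varphi=0$. Thus $u-\varphi$ solves \eqref{obs} with $s=1/2$ and right-hand side $f+\cL\varphi$, and Theorems \ref{th1} and \ref{th2} apply.\hfill$\Box$

\medskip\noindent\textbf{Proof of Theorem \ref{th4}.} Add the field $X_0=\partial_y$ and take $b=0$. On $\{y=0\}$, $d$ is then the distance of $X_1,\dots,X_q$. We use the extension theorem of Stinga and Torrea \cite{ST}, see \cite{FF} for Carnot groups, in its weak form. Let $\Phi$ be the bounded solution to $\Phi''+at^{-1}\Phi'=\Phi$ with $\Phi(0)=1$, and put $\bar u(\cdot,y)=\Phi(y\mathcal A^{1/2})u$. By the spectral theorem, $\bar u\in H^1_{X,\mathrm{loc}}$ has trace $u$, every test function $\phi$ has trace in $\operatorname{Dom}\mathcal A^{s/2}$, and
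\[
\int X\bar u\cdot X\phi\,d\mu=c(s)\,\langle\mathcal A^{s/2}u,\mathcal A^{s/2}\phi(\cdot,0)\rangle,\qquad c(s)>0.
\]
Hence $\bar u(x,y)-\varphi(x)$ solves \eqref{obs} above $\Omega$, with the locally bounded right-hand side $-\sum X_j^*X_j\varphi$. The functions $X_j\varphi$ are locally Lipschitz with respect to $d$. The result follows from Theorems \ref{th1} and \ref{th2}.\hfill$\Box$

\section{Further developments and open problems}

The transversality assumption in Theorem \ref{th3} cannot be dropped. Jerison \cite{J} found smooth domains in the Heisenberg group carrying a positive harmonic function $h$ which vanishes on the boundary and is homogeneous of degree less than one at a characteristic point. The function $-h$ solves the Signorini problem with zero obstacle and is not even Lipschitz continuous with respect to $d$.

Theorem \ref{th1} allows fields which vanish on $\Sigma$. It therefore also covers the thin obstacle problem for the extension operator of the conformally invariant fractional sub-Laplacian on the Heisenberg group \cite{FGMT}. That operator contains, as an additional field, $y$ times the central vector field.

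Three questions are not settled here. First, intrinsic regularity of a hypersurface does not imply Euclidean regularity, see \cite{MMi}, and we have not shown that the regular set is $C^\infty$ when the data are smooth. Second, we have no structure theorem for the set $\{p=0\}$. At degree two the vertical variables survive the blow-up, so Lemma \ref{liouville} does not extend to that range. Third, it would be natural to treat thin obstacles for the parabolic non-divergence operators of \cite{F}.

\end{document}
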